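# An effective partial $C^0$ estimate and the Donaldson–Sun conjecture on Bergman kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an effective partial $C^0$ estimate for polarized Kähler manifolds with $\mathrm{Ric}\ge-1$ and volume ratios at least $c$. The normalized Bergman function satisfies $\rho_k\le c^{-1}(1+Ck^{-1/3})$, which gives the upper bound conjectured by Donaldson and Sun. Their conjectured lower bound $\rho_k\ge1-\varepsilon$ is known to be false. We show that at each point it holds, with the divisibility condition they predicted, outside $O(\log(2/c))$ dyadic ranges of $k$. This count is optimal, and in the exceptional ranges we give an effective positive lower bound. The proof uses no Gromov–Hausdorff limits.

## 1. Introduction

Let $X$ be a compact connected complex $n$-manifold, and let $L$ be a Hermitian holomorphic line bundle whose curvature form $\omega\in2\pi c_1(L)$ is Kähler. Put $dV=\omega^n/n!$ and
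$$
\rho_k(x)=\Big(\frac{2\pi}{k}\Big)^n\sup\Big\{|S(x)|^2:\ S\in H^0(X,L^k),\ \int_X|S|^2dV=1\Big\}.
$$
This is $(2\pi)^n$ times the function $\rho_{\omega,k}$ of [Zha]. On a fixed manifold, $\rho_k\to1$ as $k\to\infty$ [T1].

Let $v_n=\pi^n/n!$ and $0<c\le1$. We call $X$ *$c$-noncollapsed at $p$* if
$$
\operatorname{vol}B(p,r)\ge c\,v_nr^{2n}\qquad(0<r\le1).
$$

### Previous results

A partial $C^0$ estimate is a uniform positive lower bound for $\rho_k$ over a class of manifolds. Such estimates were proved by Tian [T2, T3] for Kähler–Einstein Fano manifolds and by Donaldson–Sun [DS] for bounded Ricci curvature. Liu–Székelyhidi [LS] needed only a Ricci lower bound and a diameter bound.

K. Zhang [Zha] proved that if $\mathrm{Ric}(\omega)>-\omega$ and the Sobolev constant is at most $\Lambda$, then
$$
b\le\rho_{Dk}\le B\qquad\text{for all }k\ge1, \tag{1.1}
$$
where $D,b,B$ depend on $n$ and $\Lambda$. Guo–Song–Sturm [GSS, Theorem 1.4] obtained an estimate of this form on klt spaces with two-sided Ricci bounds. These lower bounds rest on compactness arguments, which give no estimate for $D$ or $b$. Explicit estimates are known under sectional curvature and injectivity radius bounds; see Testorf [Te].

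Zhang's theorem is a partial answer to [DS, Conjecture 5.15]. Let
$$D(c)=\operatorname{lcm}(1,2,\dots,\lfloor1/c\rfloor).$$
The conjecture concerns manifolds with $|\mathrm{Ric}|\le1$, bounded diameter and all volume ratios at least $c$. It asserts that for each $\eta<1$,
$$
\eta\le\rho_k\le(\eta c)^{-1} \tag{1.2}
$$
for all multiples $k$ of $D(c)$ beyond a uniform threshold.

S. Zhou [Zho] disproved the lower bound in (1.2), even for Kähler–Einstein manifolds. He also proved uniform $L^p$ convergence $\rho_k\to1$, and a uniform positive lower bound for all large $k$ when the orthogonal bisectional curvature is also bounded below.

To my knowledge, three questions were left open: whether the upper bound in (1.2) holds, whether divisibility by $D(c)$ suffices for some uniform lower bound, and whether the constants in (1.1) can be made effective. We answer all three affirmatively, with no upper bound on the Ricci curvature or the diameter.

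### New results

Throughout, $A$ and $C$ denote **effectively computable constants depending only on $n$**. The value of $C$ may change from line to line. A *dyadic interval* is an interval $[2^j,2^{j+1})$ with $j\in\mathbb N$.

**Theorem 1.** *Suppose that $\mathrm{Ric}(\omega)\ge-\omega$ and that $X$ is $c$-noncollapsed at $p$.*

**(a)** *For every $k\ge1$,*
$$\rho_k(p)\le c^{-1}\big(1+Ck^{-1/3}\big).$$

*Moreover, for each $0<\varepsilon\le\frac12$ there is a positive integer $q\le c^{-1}+\varepsilon$ such that the following hold for the multiples $k$ of $q$ with $k\ge(c\varepsilon)^{-A}$.*

**(b)** *For all such $k$ outside a union of at most $\varepsilon^{-A}\log(2/c)$ dyadic intervals,*
$$\rho_k(p)\ge1-\varepsilon.$$

**(c)** *If $X$ is $c$-noncollapsed at every point, then for all such $k$,*
$$\rho_k(p)\ge\exp\big(-(2/c)^A\big).$$

The integer $q$ and the exceptional intervals may depend on the polarized manifold and on $p$.

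**Corollary 2.** *Suppose that $\mathrm{Ric}(\omega)\ge-\omega$.*

1. *If $X$ is $c$-noncollapsed at $p$, then $\rho_k(p)\ge\frac12$ for some $k\le(2/c)^A$.*

2. *Suppose that $X$ is $c$-noncollapsed everywhere. Let $0<\varepsilon\le\frac12$ satisfy $c^{-1}+\varepsilon<\lfloor c^{-1}\rfloor+1$. Then for every multiple $k\ge(c\varepsilon)^{-A}$ of $D(c)$,*
$$\exp\big(-(2/c)^A\big)\le\rho_k\le(1+\varepsilon)/c\quad\text{on }X.$$
*At each point, $\rho_k\ge1-\varepsilon$ for all these $k$ outside at most $\varepsilon^{-A}\log(2/c)$ dyadic intervals.*

3. *If $n\ge2$ and the Sobolev constant is at most $\Lambda$, where $\Lambda\ge1$, then (1.1) holds with*
$$D\le\exp(A\Lambda^n),\qquad b=\exp\big(-(2\Lambda)^A\big),\qquad B=A\Lambda^n.$$

Since $\operatorname{vol}X\ge(2\pi)^n/n!$, volume comparison allows $c=e^{-C(1+\operatorname{diam}X)}$. So the Bergman kernel bound of [LS] also becomes effective. If $\mathrm{Ric}(\omega)\ge\kappa\omega$ with $0<\kappa\le1$, one can take $c=\kappa^n/C$.

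Section 8 shows that the factor $\log(2/c)$ in (b) is optimal. It also shows that (c) and Corollary 2(1) are optimal up to the value of $A$.

### Method

Let $H_t$ be the heat kernel based at $p$. We construct an almost holomorphic section $s$ of $L^k$ with $|s|^2\approx H_{1/2k}$, and correct it by Hörmander's estimate as in Tian's peak section method [T1].

Ni's entropy formula [Ni], modeled on Perelman's, shows that $-t\log H_t$ has Hessian close to $g/2$ in $L^2$ at most scales. Counting the remaining scales by a monotone quantity is an idea familiar from Cheeger–Naber [CN].

The main problem is to construct the phase of $s$, and we do this in three steps.

- Volume comparison on the circle bundle of $L$ gives a controlled local primitive of $\omega$.
- Anderson's covering argument [An] bounds the order of the remaining holonomy. The role of this holonomy is explained in [DS].
- A weighted Hodge estimate (Lemma 7) improves the primitive from one scale to the next.

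## 2. Standard tools

From now on $\mathrm{Ric}\ge-g$, where $g=\omega(\cdot,J\cdot)$, and $X$ is $c$-noncollapsed at $p$. Write $B(r)=B(p,r)$ for the open ball, $V(r)=\operatorname{vol}B(r)$, and $d_p=\operatorname{dist}(p,\cdot)$.

Let $\Delta=\operatorname{tr}_g\nabla^2$ and $d^c=i(\bar\partial-\partial)$. The Chern connection of $L$ has curvature $-i\omega$. For real $\varphi$,
$$
|d^c\varphi|=|d\varphi|,\qquad d\varphi+i\,d^c\varphi=2\partial\varphi,\qquad |dd^c\varphi-\omega|\le C|\nabla^2\varphi-g/2|. \tag{2.1}
$$

**Volume comparison.** For $0<s\le r\le1$ and $\lambda\ge1$, Bishop–Gromov gives
$$
V(r)\le v_nr^{2n}(1+Cr^2),\qquad V(r)\le C(r/s)^{2n}V(s),\qquad V(\lambda r)\le Ce^{C\lambda}V(r).
$$
Summing over annuli, we get
$$
\int_Xe^{-d_p^2/8t}dV\le CV(\sqrt t)\qquad(0<t\le1). \tag{2.2}
$$

**Heat kernel bounds.** Let $H_t$ be the fundamental solution of $\partial_t=\Delta$ based at $p$. Put $f_t=-\log H_t$ and $\mu_t=H_t\,dV$. For $0<t\le1$,
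$$
H_t\le\frac{Ce^{-d_p^2/6t}}{V(\sqrt t)},\qquad H_t\ge\frac1{CV(\sqrt t)}\ \text{ on }B(\sqrt t),\qquad|\nabla H_t|\le\frac C{\sqrt t\,V(\sqrt t)}. \tag{2.3}
$$
The first two bounds are due to Li–Yau [LY]. The third follows from the first and from $\|\nabla e^{s\Delta}u\|_\infty\le Cs^{-1/2}\|u\|_\infty$ for $s\le1$ [BGL, §4.7]. By (2.2) and (2.3),
$$
\int e^{d_p/\sqrt t}\,d\mu_t\le C. \tag{2.4}
$$
The Cheeger–Yau comparison with hyperbolic space [CY] gives
$$
H_t(p)\ge(1-Ct)(4\pi t)^{-n}. \tag{2.5}
$$

**Mean value inequality** [SC]. If $r\le1$, $u\ge0$ and $\Delta u\ge-Cr^{-2}u$ on $B(r)$, then
$$
\sup_{B(r/2)}u\le\frac{C}{V(r)}\int_{B(r)}u\,dV. \tag{2.6}
$$

**Holomorphic sections** (see [DS, §2]). For $S\in H^0(X,L^k)$, the Bochner formulas and the Ricci lower bound give
$$
\Delta|S|^2=2|\nabla S|^2-2nk|S|^2,\qquad\Delta|\nabla S|^2\ge-Ck|\nabla S|^2. \tag{2.7}
$$
Let $\Pi$ be the orthogonal projection onto $H^0(X,L^k)$. For $k\ge2$ and smooth $s$, Hörmander's estimate gives
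$$
\int|s-\Pi s|^2dV\le\frac Ck\int|\bar\partial s|^2dV. \tag{2.8}
$$

**The dimensional HWI inequality** [EKS, §3.4]. For a probability measure $\mu=u\,dV$, put
$$h(\mu)=-\int u\log u\,dV,\qquad I(\mu)=\int|\nabla\log u|^2d\mu.$$
Let $\mu,\nu$ have smooth positive densities, and let $W$ be their $L^2$ Wasserstein distance. In real dimension $2n$ with $\mathrm{Ric}\ge-g$,
$$
e^{(h(\nu)-h(\mu))/2n}\le\cosh\frac W{\sqrt{2n}}+\sqrt{\frac{I(\mu)}{2n}}\,\sinh\frac W{\sqrt{2n}}\le e^{W^2}\Big(1+\frac{W\sqrt{I(\mu)}}{2n}\Big). \tag{2.9}
$$

All the constants in this section are effective, and none depends on $c$.

## 3. Entropy and the upper bound

Write $I(t)=I(\mu_t)$, and define
$$
\mathcal N(t)=h(\mu_t)-n\log(4\pi et),\qquad\mathcal E(t)=\int|t\nabla^2f_t-g/2|^2d\mu_t .
$$
We use the standard identities [Ni, BGL]
$$
\frac d{dt}h(\mu_t)=I=\int\Delta f_t\,d\mu_t,\qquad I'=-2\int\big(|\nabla^2f_t|^2+\mathrm{Ric}(\nabla f_t,\nabla f_t)\big)d\mu_t. \tag{3.1}
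$$
By Cauchy–Schwarz, $I'\le-I^2/n+2I$. Hence $(e^{2t}/I)'\ge e^{2t}/n$, and integration gives
$$
I(t)\le\frac{2n}{1-e^{-2t}}\le\frac nt+2n. \tag{3.2}
$$
For $\phi\ge0$, Jensen's inequality applied to $\phi/H_t$ gives
$$
\int\log\phi\,d\mu_t+h(\mu_t)\le\log\int\phi\,dV. \tag{3.3}
$$

The next lemma is a local, quantitative form of Ni's relation between entropy and asymptotic volume ratio.

**Lemma 3.** *For $0<t\le1$ we have $\log c-Ct^{1/3}\le\mathcal N(t)\le C$.*

*Proof.* For the upper bound, take $\phi=e^{-d_p^2/8t}$ in (3.3) and use (2.2) and (2.4).

For the lower bound, put $T=t^{1/3}$ and let $\nu=Z^{-1}e^{-d_p^2/4T}dV$ be a probability measure. Inequality (2.9) applies to $\nu$ by uniform approximation of its density. Put $y=\int\frac{d_p^2}{4T}\,d\nu$, so that $h(\nu)=\log Z+y$. Noncollapsing gives
$$
Z\ge\int_0^1V(r)\frac r{2T}e^{-r^2/4T}dr\ge c(4\pi T)^ne^{-CT}.
$$
Also $Z\ge e^{-1/4}V(\sqrt T)$, so $y\le C$ by (2.2).

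Comparing $\mu_t$ and $\nu$ with the point mass at $p$, we see that their Wasserstein distance satisfies $W\le C\sqrt t+2\sqrt{Ty}$. In particular $W^2\le CT$. We have $\sqrt{y/n}\le e^{(y-n)/2n}$ and $e^{(y-n)/2n}\ge e^{-1/2}$. So (3.2) gives
$$
1+\frac{W\sqrt{I(t)}}{2n}\le C+(1+t)\sqrt{\frac{Ty}{nt}}\le\sqrt{\frac Tt}\;e^{(y-n)/2n}\big(1+Ct^{1/3}\big).
$$
Now (2.9) yields
$$
\log Z+y-h(\mu_t)\le n\log(T/t)+y-n+Ct^{1/3}.
$$
Inserting the lower bound for $Z$ proves the lemma. ∎

**Proof of Theorem 1(a).** Let $S\in H^0(X,L^k)$ have $L^2$ norm one, with $S(p)\ne0$. By the Poincaré–Lelong formula, $\Delta\log|S|^2\ge-2nk$ as distributions. Together with (3.3), this gives
$$
\log|S(p)|^2\le\int\log|S|^2d\mu_t+2nkt\le2nkt-h(\mu_t).
$$
Taking $t=1/(2k)$, we obtain
$$
\rho_k(p)\le e^{-\mathcal N(1/2k)}.
$$
Lemma 3 completes the proof. ∎

**Lemma 4.** $\displaystyle\int_0^{1/2}\mathcal E(t)\,\frac{dt}t\le C\log(2/c)$.

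*Proof.* Let $\mathcal W=(t\mathcal N)'=\mathcal N+tI-n$. By Lemma 3 and (3.2), $\mathcal W\le C$ on $(0,1]$. Also
$$\int_{1/2}^1\mathcal W\,dt=\mathcal N(1)-\tfrac12\mathcal N(\tfrac12)\ge\log c-C,$$
so $\mathcal W(t_1)\ge-C\log(2/c)$ for some $t_1\in[\frac12,1]$.

We have $\mathcal E=t^2\int|\nabla^2f_t|^2d\mu_t-tI+n/2$. Thus (3.1) and (3.2) give
$$
\mathcal W'=2I-\frac nt+tI'\le-\frac2t\mathcal E+2tI\le-\frac2t\mathcal E+6n .
$$
Integrate over $[a,t_1]$ and let $a\to0$. ∎

## 4. A local primitive and its holonomy

**Lemma 5.** *There are a radius $r_0=c^3/C\le1$ and a smooth real $1$-form $\alpha_0$ on $B(r_0)$ with $d\alpha_0=\omega$ and $|\alpha_0|\le1/r_0$.*

*Proof.* Let $\pi:P\to X$ be the unit circle bundle of $L$, with real connection form $\vartheta$. Give $P$ the metric $\pi^*g+\vartheta^2$, whose fibers have length $2\pi$.

By O'Neill's formulas [Be, Chapter 9], the Ricci tensor of $P$ equals $\mathrm{Ric}-g/2$ on horizontal vectors and $n/2$ on the unit vertical vector. The mixed terms vanish because $\omega$ is parallel. Thus $\mathrm{Ric}_P\ge-3/2$.

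Fix $v\in P_p$. Suppose that the whole fiber $P_p$ lies within distance $r\le\frac12$ of $v$. Lifting geodesics horizontally gives $\pi^{-1}B(r)\subset B_P(v,2r)$. Bishop's inequality on $P$ then gives
$$2\pi c\,v_nr^{2n}\le Cr^{2n+1}.$$
It follows that some $v'\in P_p$ has distance at least $c/C$ from $v$. Smoothing $\frac12\operatorname{dist}_P(v,\cdot)$, we obtain $F\in C^\infty(P,\mathbb R)$ with
$$|dF|\le1,\qquad F(v')-F(v)\ge\lambda:=c/C.$$

Expand $F(e^{i\theta}v)=\sum_ja_je^{ij\theta}$. Then $|a_{-j}|=|a_j|$ and $\sum j^2|a_j|^2\le1$. For every $m\ge1$,
$$
\lambda\le4\sum_{j\ge1}|a_j|\le4\sum_{j=1}^m|a_j|+4m^{-1/2}.
$$
Taking $m=\lceil64/\lambda^2\rceil$, we find $l\ge1$ with $|a_l|\ge\lambda/(8m)\ge2r_0$, where $r_0=c^3/C$.

Define a smooth section of $L^l$ by
$$
\tau(x)=\frac1{2\pi}\int_0^{2\pi}F(e^{i\theta}w)\,(e^{i\theta}w)^{\otimes l}\,d\theta,\qquad w\in P_x .
$$
This does not depend on $w$, and $|\tau(p)|=|a_l|$. Differentiating along horizontal lifts gives $|\nabla\tau|\le1$. Hence $|\tau|\ge r_0$ on $B(r_0)$.

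On this ball define $\alpha_0$ by $\nabla(\tau/|\tau|)=-il\alpha_0\otimes\tau/|\tau|$. Then $d\alpha_0=\omega$ and $l|\alpha_0|\le|\nabla\tau|/|\tau|\le1/r_0$. ∎

We fix $r_0$ and $\alpha_0$ from now on.

**Lemma 6.** *Let $0<\sigma\le\frac12$. There are a radius $r_1=c^6\sigma^2/C\le r_0$, a positive integer $q\le c^{-1}+\sigma$, and a unit section $\xi$ of $L^q$ over $B(r_1)$ with*
$$\nabla\xi=-iq\alpha_0\otimes\xi .$$

*Proof.* The unitary connection $\nabla+i\alpha_0$ on $L|_{B(r_0)}$ is flat. Put $Q=\lfloor c^{-1}+\sigma\rfloor+1$, so that $1+c\sigma<Qc\le3$. For a large constant $C'=C'(n)$, put
$$s=c\sigma r_0/C',\qquad r_1=c^2\sigma s/C'.$$
Then $s+3Qr_1\le s(1+9c\sigma/C')<r_0$.

Let $\Gamma\subset U(1)$ be the holonomy group of the flat connection over $B(r_1)$. Let $\Sigma\subset\Gamma$ be the set of holonomies of loops at $p$ in $B(r_1)$ of length less than $3r_1$. This set is symmetric and contains $1$. It generates $\Gamma$, as one sees by subdividing a loop and joining the division points to $p$.

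Suppose that $|\Gamma|\ge Q$. The sets $\Sigma^j$ increase strictly until they equal $\Gamma$. Hence there are $Q$ loops of length less than $3Qr_1$ with distinct holonomies.

Pass to the universal Riemannian cover of $B(r_0)$, with base point $\hat p$. Follow each of these loops by a minimal geodesic from $p$, and lift the resulting path. This shows that every point of $B(s)$ has at least $Q$ preimages in $B(\hat p,s+3Qr_1)$. That ball is relatively compact, because its radius is less than $r_0$. Bishop's inequality therefore gives
$$
Qc\le(1+9c\sigma/C')^{2n}(1+Cs^2)\le1+c\sigma
$$
for $C'$ large, a contradiction.

Thus $q:=|\Gamma|\le c^{-1}+\sigma$. The induced flat connection on $L^q$ has trivial holonomy over $B(r_1)$. Take $\xi$ to be a unit parallel section. ∎

## 5. Improving the primitive

The following lemma needs only an $L^2$ bound on the failure of positivity of $\mathrm{Ric}+\nabla^2f$.

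**Lemma 7.** *Let $\mu=e^{-f}dV$ be a smooth probability measure on a closed Riemannian manifold, and let $\|\cdot\|_a$ denote the $L^a(\mu)$ norm. Suppose that*
$$\mathrm{Ric}+\nabla^2f\ge t^{-1}\big(\tfrac12-w\big)g$$
*for a constant $t>0$ and a continuous function $w\ge0$. Then for every smooth real $1$-form $\beta_0$ there is a smooth real function $\psi$ with*
$$
\|\beta_0-d\psi\|_2^3\le2\|\beta_0\|_4^2\Big(\sqrt t\,\|d\beta_0\|_2+\|w\|_2\|\beta_0\|_4\Big).
$$

*Proof.* Write $d_f^*$ and $\nabla_f^*$ for the adjoints in $L^2(\mu)$. Solve $d_f^*d\psi=d_f^*\beta_0$ and put $\beta=\beta_0-d\psi$. Since $d_f^*\beta=0$, the weighted Weitzenböck formula reads
$$
d_f^*d\beta=\nabla_f^*\nabla\beta+(\mathrm{Ric}+\nabla^2f)\beta. \tag{5.1}
$$

For $\eta>0$, let $u=(\eta^2+|\beta|^2)^{1/2}$ and $G=\beta/u$. Then $\nabla_jG=E\nabla_j\beta$, where
$$E=u^{-1}(\mathrm{Id}-u^{-2}\beta\otimes\beta),\qquad0\le E\le\eta^{-1}.$$
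Hence $\langle\nabla\beta,\nabla G\rangle\ge\eta|\nabla G|^2$. On the other hand,
$$
\langle d\beta,dG\rangle\le\sqrt2\,|d\beta||\nabla G|\le\eta|\nabla G|^2+\frac{|d\beta|^2}{2\eta}.
$$
Pairing (5.1) with $G$ therefore gives
$$
\int\big(\tfrac12-w\big)\frac{|\beta|^2}u\,d\mu\le\frac t{2\eta}\|d\beta\|_2^2 .
$$
Use $|\beta|-\eta\le|\beta|^2/u\le|\beta|$ and optimize in $\eta$. The result is
$$
\|\beta\|_1\le2\sqrt t\,\|d\beta\|_2+2\|w\|_2\|\beta\|_2. \tag{5.2}
$$

Since $\beta$ is orthogonal to $d\psi$, we have $\|\beta\|_2\le\|\beta_0\|_2\le\|\beta_0\|_4$. Orthogonality and Hölder's inequality also give
$$
\|\beta\|_2^2=\int\langle\beta,\beta_0\rangle d\mu\le\|\beta\|_1^{1/2}\|\beta\|_2^{1/2}\|\beta_0\|_4 .
$$
Thus $\|\beta\|_2^3\le\|\beta\|_1\|\beta_0\|_4^2$. Now apply (5.2), noting that $d\beta=d\beta_0$. ∎

For $0<r\le r_0$, we measure the best primitive in the gauge class of $\alpha_0$ by
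$$
M(r)=1+\frac1r\inf_{\psi\in C^\infty(B(r),\mathbb R)}\Big(\frac1{V(r)}\int_{B(r)}|\alpha_0-d\psi|^2dV\Big)^{1/2}.
$$
Lemma 5 and volume comparison give
$$
M(r)\le1+\frac1{rr_0},\qquad M(s)\le C(r/s)^{n+1}M(r)\quad(s\le r). \tag{5.3}
$$

**Proposition 8.** *Let $0<\delta\le\frac14$ and $R=8\log(1/\delta)$. Suppose that*
$$0<t\le\delta,\qquad r:=R\sqrt t\le r_0,\qquad\mathcal E(t)\le\delta^2.$$
*Then there is $\psi\in C^\infty(B(r/4),\mathbb R)$ with*
$$
\Big(\int_{B(r/4)}|\alpha_0-d\psi-t\,d^cf_t|^2d\mu_t\Big)^{1/2}\le C\delta^{1/4}\sqrt t\,M(r). \tag{5.4}
$$
*Moreover, for a constant $C_0=C_0(n)$,*
$$
M(\sqrt t)\le C_0\big(1+\delta^{1/4}M(R\sqrt t)\big). \tag{5.5}
$$

*Proof.* Write $f=f_t$ and $M=M(r)$.

*Step 1: a bounded primitive.* The square integrable forms $d\psi$ with $\psi\in W^{1,2}_{\rm loc}(B(r))$ form a closed subspace of $L^2(B(r),dV)$. This follows from connectedness and local Poincaré inequalities. Let $\alpha=\alpha_0-d\psi_1$ be the component of $\alpha_0$ orthogonal to this subspace.

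Then $d^*\alpha=0$. So $\psi_1$ is smooth, and it attains the infimum defining $M$. Since $d^*d\alpha=d^*\omega=0$, Bochner's formula gives $\Delta|\alpha|^2\ge-2|\alpha|^2$. By (2.6),
$$|\alpha|\le CrM\quad\text{on }B(r/2).$$

*Step 2: the hypotheses of Lemma 7.* Choose a smooth cutoff $0\le\chi\le1$ supported in $B(r/2)$, with $\chi=1$ on $B(r/4)$ and $|d\chi|\le C/r$. On $X$, put
$$\beta_0=\chi\alpha-t\,d^cf.$$
All norms below are taken with respect to $\mu_t$. Integration by parts gives
$$
\|\nabla f\|_4^4=\int\big(|\nabla f|^2\Delta f+2\nabla^2f(\nabla f,\nabla f)\big)d\mu_t\le C\|\nabla^2f\|_2\|\nabla f\|_4^2 .
$$
Since $\mathcal E(t)\le1$, it follows that $\|\nabla f\|_4^2\le C/t$. Therefore
$$\|\beta_0\|_4\le CR\sqrt t\,M.$$

Next,
$$d\beta_0=d\chi\wedge\alpha+(\chi-1)\omega+(\omega-t\,dd^cf).$$
The first two terms are bounded by $CM$ and vanish on $B(r/4)$. By (2.4), the complement of this ball has $\mu_t$-measure at most $Ce^{-R/4}=C\delta^2$. By (2.1), the last term has $L^2$ norm at most $C\delta$. Thus
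$$\|d\beta_0\|_2\le C\delta M.$$

The curvature hypothesis of Lemma 7 holds with $w=t+|t\nabla^2f-g/2|$, and $\|w\|_2\le2\delta$.

*Step 3: conclusion.* Lemma 7 gives $\psi_2$ with
$$
\|\beta_0-d\psi_2\|_2\le CR\delta^{1/3}\sqrt t\,M\le C\delta^{1/4}\sqrt t\,M.
$$
So (5.4) holds with $\psi=\psi_1+\psi_2$.

Finally, $B(\sqrt t)\subset B(r/4)$. On $B(\sqrt t)$ we have $dV/V(\sqrt t)\le C\,d\mu_t$ by (2.3). Hence (5.5) follows from (5.4) and $\|t\,d^cf\|_2\le C\sqrt t$. ∎

We now iterate (5.5). At most scales this gives a bound on $M$ that does not depend on $c$.

**Proposition 9.** *There is an effective constant $C_1=C_1(n)$ such that the set $\{r\in(0,r_0]:M(r)>C_1\}$ is covered by at most $C\log(2/c)$ intervals of the form $[a,2a]$.*

*Proof.* Fix $\delta_0=\delta_0(n)\le\frac14$ with $C_0\delta_0^{1/4}\le\frac14$. Put $R_0=8\log(1/\delta_0)$ and $r_*=\sqrt{\delta_0}\,r_0$. By Lemma 4,
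$$
\int_{r_*/R_0}^{r_*}\sum_{j\ge1}\mathcal E(u^2R_0^{-2j})\frac{du}u\le C\log(2/c).
$$
So we can choose $u\in[r_*/R_0,r_*]$ such that the radii $s_j=uR_0^{-j}$ satisfy
$$\sum_{j\ge1}\mathcal E(s_j^2)\le C\log(2/c).$$
Call $j\ge1$ *good* if $\mathcal E(s_j^2)\le\delta_0^2$, and *bad* otherwise. There are at most $C\log(2/c)$ bad indices.

Let $a_j=\max\{0,\log(M(s_j)/4C_0)\}$. By (5.3), $a_0\le C\log(2/c)$, and $a_j\le a_{j-1}+C$ for all $j\ge1$. If $j$ is good, (5.5) gives
$$
M(s_j)\le C_0+\tfrac14M(s_{j-1})\le\tfrac12\max\{4C_0,M(s_{j-1})\}.
$$
In that case $a_j\le\max\{0,a_{j-1}-\log2\}$.

The nonnegative sequence $a_j$ thus increases only at bad indices, by a total of at most $C\log(2/c)$. It drops by at least $\log2$ at each good index with $a_j>0$. Hence $a_j>0$ for at most $C\log(2/c)$ indices.

If $a_j=0$, then (5.3) gives $M\le C_1$ on $[s_{j+1},s_j]$. Each of the remaining intervals $[s_{j+1},s_j]$, and also $[s_0,r_0]$, has ratio of endpoints at most $C$. This proves the proposition. ∎

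## 6. Peak sections

**Proposition 10.** *Let $q,r_1,\xi$ be as in Lemma 6, and let $k$ be a positive multiple of $q$. Let $0<\delta\le\frac14$ and $R=8\log(1/\delta)$. Suppose that some $t$ satisfies*
$$
1\le2kt\le1+\delta,\quad t\le\delta,\quad R\sqrt t\le r_1,\quad\mathcal E(t)\le\delta^2,\quad M(R\sqrt t)\le C_1.
$$
*Then $\rho_k(p)\ge1-C\delta^{1/(8n+4)}$.*

*Proof.* Note that $k\ge2$. Put $r=R\sqrt t$, $V=V(\sqrt t)$, $\gamma=2kt$ and
$$\Phi=H_t^\gamma/H_t(p)^{\gamma-1}.$$
By (2.3), $H_t\le CH_t(p)$. Since $0\le\gamma-1\le\delta$, we get
$$
\Phi(p)=H_t(p),\qquad\Phi\le(1+C\delta)H_t,\qquad|\nabla\Phi|\le\frac C{\sqrt t\,V}. \tag{6.1}
$$

Take $\psi$ from Proposition 8. On $B(r/4)$, put
$$\beta=\alpha_0-d\psi-t\,d^cf_t,\qquad s_0=\Phi^{1/2}e^{ik\psi}\,\xi^{\otimes k/q}.$$
Since $d\log\Phi^{1/2}=-kt\,df_t$, identity (2.1) gives
$$
\nabla s_0=-k\big(t\,df_t+i(\alpha_0-d\psi)\big)\otimes s_0=-k\big(2t\,\partial f_t+i\beta\big)\otimes s_0 .
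$$
Thus $\bar\partial s_0=-ik\beta^{0,1}\otimes s_0$.

Choose a smooth cutoff $0\le\zeta\le1$ supported in $B(r/4)$, with $\zeta=1$ on $B(r/8)$ and $|d\zeta|\le C/r$. Put $s=\zeta s_0$. By (2.4), $\mu_t(X\setminus B(r/8))\le C\delta$. Together with (5.4) and (6.1), this gives
$$
\int|\bar\partial s|^2dV\le C\big(t^{-1}\delta+k^2t\,\delta^{1/2}\big)\le Ck\delta^{1/2}.
$$

Let $S=\Pi s$. In $L^2(dV)$ we have $\|S\|^2\le\|s\|^2\le1+C\delta$, and (2.8) gives $\|S-s\|\le C\delta^{1/4}$. Hence $u=|S|^2-\Phi$ satisfies
$$
\int|u|\,dV\le\|S-s\|\big(\|S\|+\|s\|\big)+\int(1-\zeta^2)\Phi\,dV\le C\delta^{1/4}. \tag{6.2}
$$

Integrating the first formula in (2.7) gives $\|\nabla S\|^2=nk\|S\|^2\le C/t$. By (2.6) and (2.7), on $B(\sqrt t/2)$ we have
$$|S|^2\le C/V,\qquad|\nabla S|^2\le C/(tV).$$
So $|\nabla u|\le C/(\sqrt t\,V)$ on this ball. For $0<\lambda\le\frac12$, average over $B(\lambda\sqrt t)$ and use (6.2) and volume comparison:
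$$
|u(p)|\le\frac CV\big(\lambda^{-2n}\delta^{1/4}+\lambda\big).
$$

Take $\lambda=\frac12\delta^{1/(8n+4)}$. Since $1/V\le CH_t(p)$, we obtain
$$
|S(p)|^2\ge\big(1-C\delta^{1/(8n+4)}\big)H_t(p).
$$
By (2.5), $H_t(p)\ge(1-C\delta)(k/2\pi)^n$. As $\|S\|^2\le1+C\delta$, the proposition follows. ∎

## 7. Proofs of the lower bounds

**Proposition 11.** *Let $\sigma,\eta\in(0,\frac12]$, and let $q$ be given by Lemma 6 for $\sigma$. There is a family of at most $C\eta^{-(24n+12)}\log(2/c)$ dyadic intervals with the following property. If $k$ is a multiple of $q$ outside these intervals and*
$$
k\ge Cc^{-12}\sigma^{-4}\eta^{-(8n+4)}, \tag{7.1}
$$
*then $\rho_k(p)\ge1-\eta$.*

*Proof.* Choose $\delta=(\eta/C)^{8n+4}\le\frac14$ so that the error in Proposition 10 is at most $\eta$. Let $R=8\log(1/\delta)$. For $j\ge1$, put $T_j=[2^{-j-2},2^{-j}]$. Declare $[2^j,2^{j+1})$ exceptional if either

- $\int_{T_j}\mathcal E\,dt/t>\delta^3/2$, or
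- some $t\in T_j$ has $R\sqrt t\le r_0$ and $M(R\sqrt t)>C_1$.

By Lemma 4, the first case occurs for at most $C\delta^{-3}\log(2/c)$ values of $j$. An interval $[a,2a]$ meets at most five of the sets $\{R\sqrt t:t\in T_j\}$. So by Proposition 9, the second case occurs for at most $C\log(2/c)$ values of $j$.

Suppose that $k$ lies in a non-exceptional interval $[2^j,2^{j+1})$. The interval $[\frac1{2k},\frac{1+\delta}{2k}]$ lies in $T_j$, and its $dt/t$-measure is at least $\delta/2$. It therefore contains some $t$ with $\mathcal E(t)\le\delta^2$.

We have $t\le1/k$, $R^2\le C/\delta$ and $r_1=c^6\sigma^2/C$. So (7.1) ensures that $t\le\delta$ and $R\sqrt t\le r_1$. Then $M(R\sqrt t)\le C_1$, because the interval is not exceptional. Proposition 10 now applies. ∎

**Proof of Theorem 1(b).** Take $\sigma=\eta=\varepsilon$ in Proposition 11. ∎

**Proof of Theorem 1(c).** We multiply sections from a non-exceptional interval, in the same way that powers of sections are used in [DS, Zha].

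Apply Proposition 11 with $\sigma=\varepsilon$ and $\eta=\frac12$. The integer $q$ is the same as in (b), and there are $\ell\le C\log(2/c)$ exceptional intervals. Let $k\ge(c\varepsilon)^{-A}$ be a multiple of $q$.

The interval $[2^{-\ell-4}k,\,k/8]$ contains at least $\ell+1$ powers of two. Choose one of them, $N$, such that $[N,2N)$ is not exceptional. If $A$ is large, then $N$ satisfies (7.1) and $N\ge5q$. By part (a), we may also assume that $\rho_j\le2/c$ on $X$ for all $j\ge N$.

Let $m=\lfloor2k/(3N)\rfloor\ge5$. Then $1.5N\le k/m<1.8N$. Write $k=k_1+\dots+k_m$, where each $k_i$ is a multiple of $q$ with $|k_i-k/m|<q$. Then every $k_i$ lies in $[N,2N)$. So there are sections $S_i\in H^0(X,L^{k_i})$ of $L^2$ norm one with
$$
|S_i(p)|^2\ge\frac12\Big(\frac{k_i}{2\pi}\Big)^n\ge\frac c4\sup_X|S_i|^2 .
$$
The product $S=S_1\cdots S_m$ satisfies $\|S\|^2\le\prod_{i\ge2}\sup|S_i|^2$. Hence
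$$
\rho_k(p)\ge\frac12\Big(\frac Nk\Big)^n\Big(\frac c4\Big)^{m-1}.
$$
Since $m\le k/N\le2^{\ell+4}\le(2/c)^C$, the right side is at least $\exp(-(2/c)^A)$ for $A$ large. ∎

**Proof of Corollary 2.** In each part we enlarge $A$ at the end.

(1) Take $\varepsilon=\frac12$ in Theorem 1(b). Among the first $C\log(2/c)$ dyadic intervals above $\max\{q,(2/c)^A\}$, one is not exceptional. It contains a multiple of $q$.

(2) The condition on $\varepsilon$ forces $q\le\lfloor1/c\rfloor$. So $q$ divides $D(c)$ at every point, and Theorem 1 applies.

(3) The Sobolev bound implies that $X$ is $c$-noncollapsed everywhere with $c=\Lambda^{-n}/C$ [He, Lemma 2.2]. Apply Theorem 1 with $\varepsilon=\frac12$, and take
$$D=\lceil(2/c)^A\rceil\cdot\operatorname{lcm}(1,\dots,\lfloor1/c\rfloor+1).$$
Chebyshev's bound for the least common multiple gives $D\le e^{C/c}$. ∎

## 8. Sharpness of the dependence on $c$

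For integers $m,\nu\ge2$, consider the metric $\Theta^{-1}dx^2+\Theta\,d\theta^2$, where $x\in[0,1]$, $\theta\in\mathbb R/2\pi\mathbb Z$ and
$$
\Theta(x)=\frac2m\,x(1-x)+\Big(1-\frac1m\Big)\frac2\nu\big(1-x^\nu-(1-x)^\nu\big).
$$
The function $\Theta$ is concave and vanishes at the endpoints with slopes $\pm2$. So this is a smooth metric of nonnegative curvature on $\mathbb P^1$. It has area $2\pi$ and is polarized by $\mathcal O(1)$.

Its diameter is at most $\int_0^1\Theta^{-1/2}dx\le\pi\sqrt{m/2}$. By Bishop–Gromov, it is $c$-noncollapsed everywhere with $c=1/(3m)$.

The monomial sections of $\mathcal O(k)$ are orthogonal. Their squared pointwise norms are proportional to
$$\exp\Big(2\int_{1/2}^x\frac{j-ky}{\Theta(y)}\,dy\Big),\qquad0\le j\le k.$$
Let $\nu\to\infty$. By dominated convergence, for $0<x<1$,
$$
\rho_k(x)\longrightarrow\rho_k^\infty(x)=\Big(m+\frac1k\Big)\sum_{j=0}^k\binom{km}{jm}x^{jm}(1-x)^{(k-j)m}.
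$$
The sum is the probability that a binomial variable with parameters $km$ and $x$ is divisible by $m$. With $a=\operatorname{dist}(kx,\mathbb Z)$, Bernstein's inequality gives
$$
\rho_k^\infty(x)\le4m\exp\Big(-\frac{ma^2}{3kx}\Big).
$$

Take $m$ large. Each example below involves only finitely many $k$, so it persists for the smooth metrics with $\nu$ large.

- **Theorem 1(c).** For any given $k$, take $x=1/(2k)$. Then $\rho_k^\infty(x)\le4me^{-m/6}$. So no uniform lower bound can exceed $e^{-1/(Cc)}$ for small $c$, whatever threshold or divisibility condition is imposed on $k$.

- **Corollary 2(1).** Take $x=\sqrt2-1$. Then $a\ge1/(4k)$, so $\rho_k^\infty(x)<\frac12$ for all $k\le m^{1/4}$. Polynomial dependence on $1/c$ is therefore necessary.

- **Theorem 1(b).** Take $x$ so small that $1/x$ exceeds both $4(3m+1)$ and the threshold for $k$. For any $q\le3m+1$, each dyadic interval in $[2/x,\sqrt m/x]$ contains a multiple $k$ of $q$ with $a\ge\frac14$. For this $k$ we have $\rho_k^\infty(x)\le4me^{-\sqrt m/48}<\frac12$. So at least $\frac12\log_2m-3$ intervals are exceptional.

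Taking products with $\mathbb P^{n-1}$ gives the same conclusions in every dimension.
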